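\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\holim}{holim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
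\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\pD}{{}^pD}

\title[Cohen--Lenstra heuristics for modular degrees]{Cohen--Lenstra heuristics for modular degrees of elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the function field analogue of Watkins's Cohen--Lenstra heuristic for modular degrees. For every prime $\ell\ge5$, the $\ell$-adic adjoint Selmer groups of elliptic curves over $\F_q(t)$ become Cohen--Lenstra distributed as first the height and then $q\not\equiv1\pmod\ell$ tend to infinity. We also determine each moment for all large fixed $q$, with a power saving. These results come from a vanishing theorem, in a linear range, for the cohomology of the space of Weierstrass equations with coefficients in a Weil representation. We deduce it from a local big monodromy theorem, working directly in positive characteristic.
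\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{modular degree} $m_E$ of an elliptic curve $E/\Q$ of conductor $N$ is the least degree of a nonconstant map $X_0(N)\to E$. Watkins \cite{Wat} computed $m_E$ for many curves. He found that its divisibility by odd primes appears to follow the law that Cohen and Lenstra \cite{CL} predict for class numbers. (This is distinct from his conjecture that $2^{\operatorname{rank}E}$ divides $m_E$.) The following is one precise form of his observation, in which the condition on the discriminant removes the influence of Tamagawa numbers.

\begin{conjecture}[cf.\ \cite{Wat}]\label{conj}
Let $\ell\ge5$ be prime. Among elliptic curves over $\Q$ with squarefree discriminant, ordered by height, those with $\ell\mid m_E$ have density $1-\prod_{i\ge1}(1-\ell^{-i})$.
\end{conjecture}

For class groups, the analogous prediction over function fields is a theorem of Ellenberg, Venkatesh, and Westerland. For a finite abelian $\ell$-group $A$, put
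$$\mu_\ell(A)=\frac{\prod_{i\ge1}(1-\ell^{-i})}{|\Aut A|}.$$

\begin{theorem}[{\cite[Theorem 1.2]{EVW}}]\label{evw}
Let $\ell$ be an odd prime. The upper and lower densities of imaginary quadratic extensions of $\F_q(t)$ whose class group has $\ell$-part $A$ both tend to $\mu_\ell(A)$ as $q\to\infty$ with $\gcd(q,2\ell)=1$ and $q\not\equiv1\pmod\ell$.
\end{theorem}

We prove the analogue of Conjecture \ref{conj} in the same sense. Let $\mathfrak E_d$ be the set of isomorphism classes of elliptic curves over $\F_q(t)$ with minimal discriminant of degree $12d$ and split multiplicative reduction at $\infty$. Such a curve, of conductor $\mathfrak n\infty$, is covered by the Drinfeld modular curve $X_0(\mathfrak n)$, and $m_E$ denotes the least degree of such a cover. Its \emph{adjoint Selmer group} is the group of everywhere unramified classes
$$\Sel(E)=H^1\bigl(\PP^1_{\F_q},\,j_*(\ad^0T_\ell E\otimes\Q_\ell/\Z_\ell)\bigr),$$
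where $j$ is the inclusion of the generic point and $\ad^0$ denotes trace zero endomorphisms.

\begin{theorem}\label{main}
Let $\ell\ge5$ be prime, let $A$ be a finite abelian $\ell$-group, and let $\kappa\ge0$. Write $\delta_A^\pm(q)$ and $\delta_\kappa^\pm(q)$ for the upper and lower limits, as $d\to\infty$, of
$$\frac{|\{E\in\mathfrak E_d:\Sel(E)\cong A\}|}{|\mathfrak E_d|}\qquad\text{and}\qquad\frac{|\{E\in\mathfrak E_d:\ord_\ell m_E=\kappa\}|}{|\mathfrak E_d|}$$
respectively. As $q\to\infty$ with $\gcd(q,6\ell)=1$ and $q\not\equiv1\pmod\ell$,
$$\delta_A^\pm(q)\to\mu_\ell(A),\qquad\delta_\kappa^\pm(q)\to\ell^{-\kappa}\prod_{i>\kappa}(1-\ell^{-i}).$$
\end{theorem}

Landesman and Levy \cite{LL1} strengthened Theorem \ref{evw} by finding each moment of the class group exactly for large fixed $q$, and Ma \cite{Ma} has sharpened their error terms. We obtain exact moments as well. Let $\mathfrak S_d\subseteq\mathfrak E_d$ consist of the curves whose minimal discriminant is a squarefree divisor on $\PP^1$.

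\begin{theorem}\label{moments}
Let $\ell\ge5$ be prime and let $H$ be a finite abelian $\ell$-group. There are $c_H,q_H,d_H>0$ such that, for all $q\ge q_H$ prime to $6\ell$ and all $d\ge d_H$,
$$\left|\frac1{|\mathfrak S_d|}\sum_{E\in\mathfrak S_d}|\Sur(\Sel(E),H)|-\bigl|(\wedge^2H)[q-1]\bigr|\right|\le q^{-c_Hd}.$$
\end{theorem}

As for class groups, $q_H$ grows with $H$, so we do not obtain the full distribution at a fixed $q$. We do not treat $\ell=3$.

We know of no earlier case of Watkins's heuristic for an odd prime over any global field. The closest results concern the usual Selmer groups of $E$. In the family of all elliptic curves these have been studied by orbit parametrizations for $n$-Selmer groups with $n\le5$ (see \cite{BSW}), and in the limit where $q$ tends to infinity \emph{before} the height \cite{Lan,FLR}. With the height tending to infinity first, Ellenberg and Landesman \cite{EL} and Landesman and Levy \cite{LL2} treat quadratic twist families. Such families say nothing about our problem, because $\ad^0T_\ell E$ is unchanged by twisting.

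Following \cite{EVW}, we express a moment through the Grothendieck--Lefschetz formula. The variety involved is a space $S$ of Weierstrass equations, and the coefficients form a permutation sheaf $\omega$. The main difference from \cite{EVW,LL1} is that $S$ is not a configuration space. The topology of Hurwitz spaces does not apply to it, and no comparison of its cohomology with characteristic zero is available. We prove (Theorem \ref{vanishing}) that the nonconstant part of $\omega$ has no cohomology in a range of degrees linear in $d$, as follows.
\begin{itemize}
\item Near an equation with fibers of type $I_0^*$, we cut out certain direct summands of $\omega$.
\item We restrict to a linear space of equations with many deep singularities. Big monodromy at each singularity shows that low degree cohomology is detected on these summands.
\item We move the $I_0^*$ fibers around the line by twisting. This kills all low degree cohomology of the summands, except what comes from constant sheaves.
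\end{itemize}

Several ingredients are adapted from elsewhere. Restriction to a degenerate linear space is in the spirit of the Lefschetz theorems of Goresky and MacPherson \cite{GM}, and Sawin \cite{Saw} used semiperversity to get linear ranges in arithmetic problems. Our cubical diagrams resemble those of Goodwillie and Weiss \cite{GW}. Section \ref{sec:weil} uses the viewpoint of Howe duality \cite{GH}, and our summands are modeled on the Lagrangian boundary conditions of abelian Chern--Simons theory \cite{KS}. The monodromy argument follows the pattern of work of Katz \cite{Kat93} and Hall \cite{Hal}.

Section \ref{sec:weil} contains the group theory, and Section \ref{sec:mono} studies local monodromy. Section \ref{sec:van} proves the vanishing theorem. Section \ref{sec:count} bounds the remaining Betti numbers and proves Theorem \ref{moments}. Section \ref{sec:CL} deduces Theorem \ref{main}.

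\subsection{Notations}
Fix a prime $\ell\ge5$, a nonzero finite abelian $\ell$-group $H$, and a ring $R=\Z/\ell^\nu$ with $\ell^\nu H=0$. Write $\Pi^\vee=\Hom(\Pi,R)$. Let $\Lambda=\overline\Q_\ell$, and fix an injective character $\varepsilon:R\to\Lambda^\times$. Let $k=\overline\F_q$, of characteristic $p\nmid6\ell$. Varieties are over $k$, with Tate twists ignored, unless we say otherwise. All constants, and the meaning of ``$n$ is large'', depend only on $H$ and $R$.

We use three standard facts \cite[\S4]{BBD}, \cite{Spr}. In them $Y$ and $Y'$ are smooth and equidimensional.
\begin{enumerate}
\item[(P1)] Pullback along $Y'\to Y$ sends $\pD^{\ge\dim Y-1}$ to $\pD^{\ge\dim Y'-1}$. For quasi-finite $f$, the functor $Rf_*$ is left $t$-exact.
\item[(P2)] If $\cK\in\pD^{\ge\dim Y-1}(Y)$ and $Z\subset Y$ is closed of codimension at least $\gamma$, then $H^i_Z(Y,\cK)=0$ for $i<\gamma-1$.
\item[(P3)] If $\Gm$ acts on an affine space $Y$ with positive weights and the cohomology sheaves of $\cK$ are equivariant, then $R\Gamma(Y,\cK)=\cK_0$.
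\end{enumerate}
Diagrams of complexes are formed with functorial resolutions, so that their homotopy limits are defined.

\section{Weil representations and torsors}\label{sec:weil}

Let $V$ be a free $R$-module of finite rank with a perfect alternating form. Give $M=H\oplus H^\vee$ its hyperbolic symmetric form, so that $V\otimes M$ has a perfect alternating form. Let $\omega(V)$ be the space of functions $V\otimes H\to\Lambda$. It carries operators $[u]$, for $u\in V\otimes M$, with
$$[u][u']=\varepsilon(\tfrac12\langle u,u'\rangle)[u+u'].$$
Here $V\otimes H$ acts by translations and $V\otimes H^\vee$ by multiplication by characters. The permutation action of $\Sp(V)$ satisfies $g[u]g^{-1}=[gu]$, and $\omega$ turns orthogonal sums into tensor products.

For an isotropic subgroup $I\subset V\otimes M$ and a character $\chi$ of $I$, let $P_{I,\chi}$ be the projector to the $\chi$-eigenspace. By the Stone--von Neumann theorem, $\omega(V)^I$ is irreducible under the operators from $I^\perp/I$ and has dimension $|I^\perp/I|^{1/2}$.

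Let $\cL$ be the set of subgroups $\lambda\subset M$ with $\lambda^\perp=\lambda$. Such a subgroup is determined by its image $H'\subseteq H$ and an alternating form on $H'$. The line fixed by $V\otimes\lambda$ is spanned by a function $\delta_\lambda$ supported on $V\otimes H'$, where it equals $\beta(v\wedge v)$. Here $v\wedge v\in\wedge^2H'$ is obtained by contracting with the form on $V$, and $\beta$ is a character of $\wedge^2H'$. The map $\lambda\mapsto(H',\beta)$ is a bijection onto the set of such pairs.

\begin{lemma}\label{weil}
\begin{enumerate}
\item $P_{I,\chi}\delta_\lambda\ne0$ if and only if $\chi$ is trivial on $I\cap(V\otimes\lambda)$.
\item There is $n_H$ such that the $\delta_\lambda$ form a basis of $\omega(V)^{\Sp(V)}$ whenever $V$ has rank at least $n_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Vectors $[u]\delta_\lambda$ with $u$ in distinct cosets of $V\otimes\lambda$ have distinct eigencharacters under $V\otimes\lambda$, so they are independent. This gives (1). By \cite[Theorem 2.14]{Mic}, in large rank the orbit of $v\in V\otimes H$ is determined by the least $H'$ with $v\in V\otimes H'$ and by $v\wedge v\in\wedge^2H'$, and all such pairs occur. Part (2) follows by Fourier inversion on $\wedge^2H'$ and induction on $H'$.
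\end{proof}

\begin{lemma}\label{torsor}
Let $A=\Sym^2R^2$, let $\Pi$ be a finite $R$-module, and let $G$ be a profinite group surjecting onto $\SL_2(R)$ with kernel $G_0$. Let $\psi\in H^1(G,A\otimes\Pi)$ be nonzero, and trivial on a subgroup that maps onto the upper unipotent subgroup. Then $\psi(G_0)=A\otimes\Pi'$ for a nonzero submodule $\Pi'\subseteq\Pi$.
\end{lemma}

\begin{proof}
Since $A/\ell$ is absolutely irreducible, $\SL_2(R)$ spans $\End(A)$. So the submodule $\psi(G_0)$ has the form $A\otimes\Pi'$. Suppose it is zero. Then $\psi$ comes from a cocycle of $\SL_2(R)$, which we pull back to a cocycle $z$ of $\SL_2(\Z)$.

Take the generators $\varsigma:(X,Y)\mapsto(Y,-X)$ and $\tau:(X,Y)\mapsto(X,X+Y)$. The orders of $\varsigma$ and $\varsigma\tau$ are prime to $\ell$, so we may assume that $z(\varsigma)=0$ and $z(\varsigma\tau)=(\varsigma\tau-1)f$ for some $f$. Then $z(\tau)=(\tau-\varsigma)f$. By hypothesis this lies in the image of $\tau-1$, so $X^2$ and $Y^2$ have the same coefficient in $f$. Therefore $f=f_1+f_2$ with $f_1$ fixed by $\varsigma$ and $f_2$ fixed by $\varsigma\tau$. Thus $z$ is the coboundary of $f_1$, a contradiction.
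\end{proof}

\section{Monodromy near singular Weierstrass equations}\label{sec:mono}

\subsection{Definitions}
Let $W_n$ be the affine space of pairs $w=(a,b)$ of polynomials in $t$ of degrees at most $2n$ and $3n$, viewed as sections of line bundles on $\PP^1$. Let $U_n\subset W_n$ be the open set where the section $\Delta_w=4a^3+27b^2$ of $\mathcal O(6n)$ has only simple zeros.

Let $\cA$ be the symmetric square of the $\ell^\nu$-torsion of the smooth locus of $Y^2=X^3+aX+b$. It is insensitive to quadratic twists by units, so it is a sheaf on $\PP^1\times W_n$ even when $n$ is odd. Its stalks have rank $3$, $1$, and $0$ at smooth, nodal, and cuspidal fibers. Put $\cV=R^1\mathrm{pr}_*\cA$, a sheaf on $W_n$.

Let $\mu(w)$ be the sum of the multiplicities of the multiple zeros of $\Delta_w$, with $\mu(w)=\infty$ if $\Delta_w=0$. Call $w$ \emph{mild} if $\mu(w)\le n/K$, where $K\ge2$ is the constant chosen in the proof of Proposition \ref{product}.

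\begin{lemma}\label{mild}
\begin{enumerate}
\item For $h\le2n$, the locus $\mu(w)\ge h$ has codimension at least $(h-1)/4$.
\item If $w$ is mild, the monodromy group of the $\ell^\nu$-torsion of the corresponding curve over $k(t)$ is $\SL_2(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the locus in (1), $\Delta_w$ vanishes on a divisor $\sum h_ix_i$ of degree $h-1$ or $h$ with all $h_i\ge2$. The space $W_n$ surjects onto the jets along this divisor. The condition $\Delta_w\equiv0\pmod{t^{h_i}}$ has codimension at least $2$. It also has codimension at least $h_i/2$, since $a$ then determines $\pm b$ modulo $t^{\lceil h_i/2\rceil}$. Letting $x_i$ move leaves codimension at least $h_i/4$.

For (2), a simple zero of $\Delta_w$ gives a transvection. If the $\ell$-torsion were reducible, the $j$-invariant would factor through $X_0(\ell)$, and a proportion at least $\ell/(\ell+1)$ of its poles would be multiple. This contradicts mildness. So the group is $\SL_2(\F_\ell)$ modulo $\ell$, and hence is $\SL_2(R)$ because $\ell\ge5$.
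\end{proof}

Over $U_n$ the sheaf $\cA$ is tame and is a middle extension on each fiber. Hence $V=\cV|_{U_n}$ is lisse and free of rank $12n-6$, with a perfect alternating form. Let $\omega=\omega(V)$, a lisse $\Lambda$-sheaf on $U_n$ with finite monodromy. From now on $n$ is large.

\subsection{The local product structure}
Let $w$ be a mild geometric point, and let $B$ be the strict localization of $W_n$ at $w$. Let $\Gamma$ be the absolute Galois group of its function field, and write $V$ and $\omega$ also for the stalks at its geometric generic point. Let $\Sigma$ consist of the multiple zeros of $\Delta_w$ together with $\infty$.

Let $\Psi$ be the complex of nearby cycles of $\cA$ on $\PP^1\times\{w\}$, so that $V=H^1(\PP^1,\Psi)$. Since $\cA$ is locally acyclic outside a scheme finite over $B$, the formation of $\Psi$ commutes with base change \cite[Proposition 6.1]{Org}. It can therefore be computed on a trait with generic point in $U_n$, so $\Psi[1]$ is perverse and self-dual. Away from $\Sigma$ we have $\Psi=\cA_w$, with trivial action of $\Gamma$. Moreover $\mathcal H^0\Psi=\cA_w$ everywhere. This is clear at a nodal fiber. A cuspidal fiber can be deformed to one of type $II$, whose Milnor fiber has monodromy $\SL_2(R)$ and thus no invariants.

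For $x\in\Sigma$ put $\Phi_x=(\mathcal H^1\Psi)_x$ and $V_x=H^1_x(\Psi)$. These are dual free $R$-modules. By Lemma \ref{mild}(2) we have $H^2(\PP^1,\cA_w)=0$, so there is an exact sequence
\begin{equation}\label{seq}
0\to\cV_w\to V\to\bigoplus_{x\in\Sigma}\Phi_x\to0.
\end{equation}
Dually, the $V_x$ are independent direct summands of $V$. They are mutually orthogonal, and $V_x^\perp=\ker(V\to\Phi_x)$. If the fiber at $x$ is cuspidal, then $V_x$ has rank $2\ord_x\Delta_w-3$. Its radical $\Rad_x=\ker(V_x\to\Phi_x)$ is then identified, by the coboundary map, with the sections of $\cA_w$ on a punctured neighborhood of $x$. If $w'$ is a geometric point of $B$ and $x'$ is a multiple zero of $\Delta_{w'}$ specializing to $x$, then $V\to\Phi_{x'}$ factors through $\Phi_x$. Hence $V_{x'}\subseteq V_x$.

Let $D_x$ be the Weierstrass polynomial of $\Delta$ at $x$, with coefficients in $\mathcal O_B$. For $x=\infty$ we use the coordinate $1/t$ and include one extra factor $1/t$ in $D_\infty$. Products of strictly local schemes below are understood to be strictly localized.

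\begin{proposition}\label{product}
Let $\rho_x:B\to B_x$ send a pair to its remainder modulo $D_x^K$, where $B_x$ is the strict localization of the space of pairs of polynomials of degree less than $K\deg D_x$. Let $U_x\subseteq B_x$ be the locus where the discriminant has only simple zeros near $x$.
\begin{enumerate}
\item The map $\rho:B\to\prod_xB_x$ is essentially smooth, and $B\times_{W_n}U_n=\rho^{-1}(\prod_xU_x)$.
\item The germ of $\Psi$ at $x$, with its Galois action, is pulled back from $B_x$.
\item $\Gamma$ acts on $V$ through its surjection onto $\prod_x\pi_1(U_x)$. The image $N_x$ of $\pi_1(U_x)$ acts trivially on $V_x^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
A pair and its remainder have the same $D_x$, since $K\ge2$. Write $w=GD_x^K+\rho_x(w)$. The differential of $\rho_x$ is
$$\dot w\mapsto\dot w-KGD_x^{K-1}\dot D_x\pmod{D_x^K},$$
and $\dot D_x$ depends only on $\dot w$ modulo $D_x$. So the differential is reduction modulo $D_x^K$ followed by a unipotent automorphism. As $K\sum_x\deg D_x\le n+2K\le2n$, part (1) follows.

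For (2), let $\mathcal O$ be the strict local ring of $\PP^1\times B$ at $(x,w)$. The pair and its remainder define finite free $\mathcal O$-algebras $\mathfrak A$ and $\mathfrak A'$, cut out in the $(X,Y)$-plane by the cubic and its $\ell^\nu$-th division polynomial. Away from $D_x=0$ these are the schemes of nonzero torsion points. The Jacobian determinant of the two equations divides $\Delta^{\kappa_0}$ for a constant $\kappa_0$. If $K>2\kappa_0$, Hensel's lemma gives a map $\mathfrak A'\to\mathfrak A$ congruent to the identity modulo $D_x^{K-2\kappa_0}$. It is an isomorphism by Nakayama's lemma.

The graphs of negation and addition are cut out by idempotents that are universal polynomials divided by a fixed power of $\Delta$. For large $K$, the idempotents for the two group laws therefore differ by an integral multiple $\delta$ of $D_x$. Since $\delta^3=\delta$ and $1-\delta^2$ is a unit, $\delta=0$. Fix such a $K$. The two torsion local systems are then isomorphic, and (2) follows by base change for nearby cycles.

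For (3), let $\gamma\in\Gamma$. The endomorphism $\gamma-1$ of the perverse sheaf $\Psi[1]$ vanishes away from $\Sigma$, so it has punctual image. It thus factors uniquely through maps $\mathrm{var}_x(\gamma):\Phi_x\to V_x$, each depending only on the action near $x$. On $V$ we get $\gamma=\prod_x(1+\mathrm{var}_x(\gamma))$, and the factors are commuting homomorphisms. By (2), the factor at $x$ comes from the Galois group of the function field of $B_x$. By (1) and local acyclicity of smooth maps, $\Gamma$ surjects onto the product of these Galois groups. Finally, each factor is unramified over $U_x$, because $V$ is lisse on $U_n$ and $\rho$ is smooth.
\end{proof}

\begin{corollary}\label{boxes}
Over $B\times_{W_n}U_n$, the sheaf $\omega$ is a direct sum of pullbacks of external products $\boxtimes_x\omega_x$, with $\omega_x$ lisse on $U_x$. The operators $[u]$ with $u\in V_x\otimes M$ act through the factor $\omega_x$.
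\end{corollary}

\begin{proof}
For each $x$, these operators and $N_x$ generate a finite group. The groups commute, and every representation of a product of finite groups is a sum of external products.
\end{proof}

\subsection{A big monodromy theorem}
Fix $m>3$ prime to $6\ell p$ with $4m-4\ge n_H+12$. We can choose $m$ bounded independently of $p$. Say that $w$ is \emph{standard} at $x\in\A^1$ if
$$w\equiv\bigl(0,\,u(t-x)^m\bigr)\pmod{(t-x)^{2Km}}\quad\text{with }u\ne0.$$
Then $\rho_x(w)=(0,u(t-x)^m)$. The module $V_x$ has rank $4m-3$, its radical has rank $1$, and the form on $\overline V=V_x/\Rad_x$ is perfect.

\begin{theorem}\label{big}
Let $w$ be mild and standard at $x$. For every complement $V'$ of $\Rad_x$ in $V_x$, the group $N_x$ contains $\Sp(V')$, acting trivially on $V'^\perp$.
\end{theorem}

\begin{proof}
We may assume that $x=0$ and $u=1$.

\emph{Step 1: generators.} By purity, $N_x$ is generated by inertia groups along the components of the discriminant. At a generic point of such a component there is one double zero $x'$, of type $I_2$ or $II$. Near these points the discriminant is a smooth relative divisor over $\Z[1/6\ell]$, and $V$ is lisse on its complement. By Abhyankar's lemma the inertia is tame and can be computed over $\mathbb C$. Let $\gamma$ be a generator.

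In type $I_2$, two points with the same unipotent monodromy $\tau$ collide. A cocycle is a pair $z_1,z_2\in\operatorname{im}(\tau-1)$, and $z_1-z_2$ identifies $\Phi_{x'}$ with the rank $2$ module $\operatorname{im}(\tau-1)$. The half twist $(z_1,z_2)\mapsto(z_1+\tau z_2-\tau z_1,z_1)$ acts on it by $-\tau$. The map $V_{x'}\to\Phi_{x'}$ is bijective, as $\tau$ and $\tau^2$ have the same invariants. So $\gamma$ is minus a transvection on a nondegenerate plane and the identity on the orthogonal complement. In particular $\gamma^2$ is a transvection that is nontrivial on $\overline V/\ell$.

In type $II$, the module $V_{x'}$ is spanned by one vector $\alpha$. The local model is $Y^2=X^3+yX+t$, whose nodal fibers lie at $27t^2=-4y^3$. Thus $\gamma^2$ is the cube of the Dehn twist about a circle enclosing both. The monodromy $g$ of $\cA$ on this circle has order $3$, and $1+g+g^2$ maps its coinvariants isomorphically to its invariants. Hence $\gamma^2$ is a transvection along $\alpha$ with unit coefficient.

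\emph{Step 2: $\overline V/\ell$ is irreducible.} Use $\overline\F_\ell$-coefficients, and restrict to the pairs in $B_x$ with $a$ constant and $b=t^m+y_1t+y_0$. For these $\Phi_x=H^1(\A^1,\cA)$. Indeed, the family is tame and constant at infinity, and the special fiber has no cohomology on $\A^1$. The family is contracted to the origin by $\Gm$, so by (P3) its local and global monodromy groups agree. It therefore suffices to prove that, for $a=-3$, the middle cohomology $\mathcal G=\operatorname{im}(H^1_c\to H^1)$, of rank $4m-4$, is generically irreducible on the $(y_1,y_0)$-plane.

Let $\cS$ be the sheaf $\cA$ for $Y^2=X^3-3X+s$ on the $s$-line. It is a tame irreducible middle extension, and $H^1_c(\A^1,\cS)$ is spanned by the boundary class at $\infty$. The map $b$ is totally ramified at $\infty$ with index prime to $6$, so $b^*\cS$ has the same monodromy group as $\cS$. Thus $\mathcal B=R^1\mathrm{pr}_!\,b^*\cS$ is the only nonzero direct image. Since $\ell\nmid m$, pullback and trace split off the boundary class as a constant summand of $\mathcal B$, whose complement is generically $\mathcal G$.

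Take the Fourier transform \cite{Lau} of $\mathcal B$ in $y_0$, with dual variable $\eta$. Over $\eta\ne0$ it is, up to shift, the lisse sheaf
$$\widehat\cS(\eta)\otimes H^1_c\bigl(\A^1,\mathrm{AS}(-\eta(t^m+y_1t))\bigr),$$
where $\mathrm{AS}$ is the Artin--Schreier sheaf. The first factor is irreducible on the $\eta$-line. The second is irreducible on each line $\eta=\text{constant}$, being the Fourier transform of a rank one sheaf. So the product is irreducible. It follows that all generic constituents of $\mathcal B$ but one are constant in $y_0$.

If $\mathcal G$ were reducible, it would therefore have a subobject or a quotient that is constant in $y_0$. By self-duality it would have nonzero coinvariants on a general $y_0$-line. But the coinvariants of $\mathcal B$ on that line are
$$H^2_c(\A^1,\mathcal B)=H^3_c(\A^2,b^*\cS)=H^1_c(\A^1,\cS),$$
and the constant summand accounts for these.

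\emph{Step 3: the action on $\overline V$.} By \cite[Theorem 1.1]{ADW}, an irreducible subgroup of $\Sp(\overline V/\ell)$ containing a transvection is the whole group, unless it transitively permutes the summands of a nontrivial decomposition into nondegenerate subspaces. An element that moves such a summand and has $\operatorname{rank}(\gamma-1)\le2$ must be an involution exchanging two planes. No generator from Step 1 is of this kind. Hence $N_x$ surjects onto $\Sp(\overline V/\ell)$, and so onto $\Sp(\overline V)$ since $\ell\ge5$ \cite{Vas}.

\emph{Step 4: the radical.} The image of $N_x$ in $\Aut(V_x)$ contains an involution lifting $-1$. Its eigenspaces give a splitting $V_x=\Rad_x\oplus\overline V$. In this splitting the image is $\ell^i\Hom(\overline V,\Rad_x)\rtimes\Sp(\overline V)$ for some $i$.

On the locus $a=0$ in $B_x$, the sheaf $\cA$ has a summand that is constant of rank one, extended by zero across the zeros of $b$. For squarefree $b$, the coboundaries of its generator at the $m$ zeros are vectors $\alpha_1,\dots,\alpha_m$ of type $II$. Their sum is the class of a circle enclosing all the zeros, so it generates $\Rad_x$. They are independent modulo $\ell$ by \eqref{seq}, so each is nonzero in $\overline V/\ell$. Since $N_x$ contains their transvections, the component of each $\alpha_j$ in $\Rad_x$ is divisible by $\ell^i$. Summing gives $i=0$.

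Thus $N_x$ is transitive on the vectors of $V_x$ that are nonzero in $\overline V/\ell$. It contains the transvections along all of them, and hence contains $\Sp(V')$.
\end{proof}

For a polynomial $f$ write $f\cdot(a,b)=(f^2a,f^3b)$. The sheaf $\cA_{f\cdot w}$ is obtained from $\cA_w$ by replacing the stalks at the zeros of $f$ by zero.

\begin{lemma}\label{room}
Let $w$ be mild and standard at $x$. Let $V_x^*\subseteq V_x$ be the submodule attached to $x$ at the generic point of $(t-x)\cdot W_{n-1}$. Then some complement of $\Rad_x$ in $V_x$ is an orthogonal sum $V'_x\oplus V''_x$ with $V_x^*\subseteq V_x'$ and $\operatorname{rank}V''_x\ge n_H$.
\end{lemma}

\begin{proof}
Work modulo $\ell$ and write $w=(t-x)\cdot w_0$. The natural map $\cV_{(t-x)\cdot w'}\to\cV_{w'}$ is bijective at $w'=w_0$. At the generic $w'$ its kernel is the radical of $V_x^*$. Since $\cV_{w_0}$ injects into the generic stalk, a generator of $\Rad_x$ does not lie in this radical. Being orthogonal to $V_x^*$, it does not lie in $V_x^*$.

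So, over $R$, some complement of $\Rad_x$ contains $V_x^*$. The module $V_x^*$ has rank $9$ with a radical of rank $3$, so it lies in a nondegenerate summand $V_x'$ of rank $12$ of that complement.
\end{proof}

\section{Vanishing of cohomology in a linear range}\label{sec:van}

Let $S_n$ be the variety of pairs $(w,u)\in U_n\times\Gm$ such that the coefficients of $t^{2n}$ in $a$ and of $t^{3n}$ in $b$ are $-27u^4$ and $54u^6$. It is smooth of dimension $\dim W_n-1$, and $\pi:S_n\to U_n$ is finite. The scaling $(a,b)\mapsto(u^4a,u^6b)$ gives $S_n=\Gm\times S_n^1$, where $S_n^1$ is the locus $u=1$. Put $\overline\omega=\omega/\bigoplus_{\lambda\in\cL}\Lambda\delta_\lambda$.

\begin{theorem}\label{vanishing}
There is $c>0$ such that $H^i(S^1_n,\overline\omega)=0$ for all large $n$ and all $i\le cn$.
\end{theorem}

Let $j:U_n\to W_n$ be the inclusion. For a lisse sheaf $\cF$ on $U_n$, put $\cF^\natural=Rj_*(\cF\otimes\pi_*\Lambda)$. Then $R\Gamma(W_n,\cF^\natural)=R\Gamma(S_n,\cF)$, and $\cF^\natural\in\pD^{\ge\dim W_n-1}$.

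\subsection{Marked fibers of type \texorpdfstring{$I_0^*$}{I0*}}
In the space of pairs of polynomials of degree less than $12$, let $J$ be the locus with a fiber of type $I_0^*$ at $t=0$. On an \'etale neighborhood of $J$, the discriminant has a distinguished factor of degree $6$. Let $\mathcal R^b$ be the restriction to $J$ of the $b$-th direct image of $\Lambda$ from the locus where this factor is squarefree. Thus $\mathcal R^0=\Lambda$. Let $\Omega\subseteq J$ be the largest open set on which all $\mathcal R^b$ are lisse. It is dense. It is stable under twisting by units, since this action extends to the neighborhood by reduction modulo the square of the distinguished factor.

\begin{definition}
Let $Z_h\subseteq W_{n-h}\times\A^h$ be the open set of $(w',x_1,\dots,x_h)$ such that the $x_i$ are distinct and the expansion at each $x_i$ of
$$\sigma(w',x_1,\dots,x_h)=\prod_i(t-x_i)\cdot w'\in W_n$$
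lies in $\Omega$ modulo $(t-x_i)^{12}$. The map $\sigma:Z_h\to W_n$ is quasi-finite. Absorbing factors $t-x_i$ into $w'$ gives forgetful maps between the $Z_h$ over $W_n$.
\end{definition}

At a point $(w',x)$ of $Z_1$, the module $V_x$ has rank $9$ and $\Rad_x=\cA_{w',x}$. These data are compatible with generization in $Z_1$, even at points that are not mild. Indeed, the restriction map from $\Phi_x$ to its counterpart at the generic point is surjective by \eqref{seq}, hence bijective. The identification of $\Rad_x$ comes from a map of sheaves into $\sigma^*\cV$.

For $\lambda\in\cL$, consider the isotropic subgroup
$$I_{x,\lambda}=V_x\otimes\lambda+\Rad_x\otimes M.$$
Using the symmetric form on $\cA$, an element $c\in\cA_{w',x}\otimes\lambda$ defines a character of $I_{x,\lambda}$ that is trivial on the first term and is $\varepsilon(\langle\cdot,c\rangle)$ on the second. Let $P_{\lambda,c}$ be its projector. Choose generators $g_{\lambda,1},\dots,g_{\lambda,r}$ of each $\lambda$, with $r$ independent of $\lambda$, and put
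$$C_{\lambda,i}=\{\alpha\otimes g_{\lambda,i}:\alpha\in\cA_{w',x}\setminus\ell\cA_{w',x}\},\qquad e_{\lambda,i}=\sum_{c\in C_{\lambda,i}}P_{\lambda,c}.$$
Then $C_{\lambda,i}$ is a finite \'etale cover of $Z_1$, and $e_{\lambda,i}$ is an idempotent global section of $\sigma^*j_*\End(\omega)$. It therefore acts on $\sigma^*\omega^\natural$. Idempotents at different marked points commute.

A \emph{packet of type $\lambda$} is an $r$-tuple of marked points, the $i$-th of which carries $e_{\lambda,i}$. If $\lambda'\ne\lambda$, then some $g_{\lambda',i}$ lies outside $\lambda=\lambda^\perp$. At the corresponding point $x$ of a packet of type $\lambda'$,
\begin{equation}\label{mixed}
\Rad_x\otimes\lambda\text{ fixes no nonzero vector in the image of }e_{\lambda',i}.
\end{equation}
In particular $e_{\lambda',i}\delta_\lambda=0$.

For a finite set $T$, write $Z_T$ for $Z_{r|T|}$ with its points indexed by $T\times\{1,\dots,r\}$. For $\underline\lambda\in\cL^T$, let $e_{\underline\lambda}$ be the product of the idempotents of packets of these types. Let $\mathcal C_{\lambda,T}$ be the sheaf of functions on the fiber product of the covers $C_{\lambda,i}$ at all the marked points. Define
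$$F(T)=\bigoplus_{\underline\lambda\in\cL^T}R\Gamma(Z_T,e_{\underline\lambda}\sigma^*\omega^\natural),\qquad F_0(T)=\bigoplus_{\lambda\in\cL}R\Gamma(Z_T,\mathcal C_{\lambda,T}\otimes\sigma^*\Lambda^\natural).$$
These are functors for inclusions of sets $T$. One pulls back along the forgetful map and, for $F$, multiplies by the new idempotents.

Sending a function $\varphi$ in $\mathcal C_{\lambda,T}$ to $\sum_{(c_j)}\varphi((c_j))\prod_jP_{\lambda,c_j}\delta_\lambda$ defines a map from $F_0(T)$ to the summands of $F(T)$ with $\underline\lambda$ constant. By \eqref{mixed} this is a natural transformation. Let $Q(T)$ be its cone. Then
$$Q(\emptyset)=R\Gamma(S_n,\overline\omega).$$

Put $s=\lfloor c_0n\rfloor$, with $c_0>0$ chosen below. Fix $s$ disjoint \emph{blocks} of $r|\cL|$ points of $\A^1$. Let $L\subset W_n$ be the linear space of $w$ such that, at each of these points $x$,
$$w\equiv(0,u_x(t-x)^m)\pmod{(t-x)^{2Km}}\quad\text{for some }u_x\in k.$$
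The varieties $L$ and $Z_h$, for $h\le rs$, have dimension $\dim W_n-O(s)$. By Lemma \ref{mild}(1), we can choose $c_0$ so small that the non-mild locus has codimension at least $2s$ in each of them. We also require that the $u_x$ be independent linear forms on $L$ and that $6rs\le(n-rs)/K$. From now on $T\subseteq\{1,\dots,s\}$.

\subsection{Detecting cohomology at fixed marked fibers}
Let $\Theta(T)$ be the set of ways to choose, in each block indexed by $T$, a packet: that is, a type and an ordered $r$-tuple of distinct points. For $\theta\in\Theta(T)$, let $Y_\theta$ be the fiber of $Z_T$ over these positions. It is open in a linear subspace of $W_n$ containing $L$. Replacing each $Z_T$ by the disjoint union of the $Y_\theta$ of the relevant types defines functors $F^{\rm fix}$, $F_0^{\rm fix}$, and $Q^{\rm fix}$. They receive restriction maps from $F$, $F_0$, and $Q$, which are the identity for $T=\emptyset$.

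\begin{proposition}\label{fixed}
The map $Q(\emptyset)\to\holim_{|T|\ge s/4}Q^{\rm fix}(T)$ is injective on $H^i$ for $i<s/4-2$.
\end{proposition}

\begin{proof}
It suffices to show that the fibers of the corresponding maps for $F^{\rm fix}$ and $F_0^{\rm fix}$ have no cohomology in degrees less than $s/4-1$. We treat $F^{\rm fix}$ first. We have $F^{\rm fix}(T)=R\Gamma(W_n,\cK(T))$, where
$$\cK(T)=\bigoplus_{\theta\in\Theta(T)}R\iota_{\theta*}\,e_\theta\,\iota_\theta^*\omega^\natural$$
and $\iota_\theta:Y_\theta\to W_n$ is the inclusion. The fiber in question is an iterated extension of the complexes $R\Gamma(W_n,\cK_T)$ with $|T|<s/4$. Here $\cK_T$ is the total fiber of the cube $T'\mapsto\cK(T')$ indexed by $T'\supseteq T$.

Everything is equivariant for scaling, so (P3) gives $R\Gamma(W_n,\cK_T)=R\Gamma(L,\cK_T|_L)$. By (P1), applied through the closures of the $Y_\theta$, we have $\cK_T|_L\in\pD^{\ge\dim L-1}$. Call a block standard for $w$ if $w$ is standard at all its points. Outside a closed subset of codimension at least $s/2$, a point $w\in L$ is mild and has more than $s/2$ standard blocks. By (P2), it remains to show that the stalk of $\cK_T$ at such a point lies in degrees at least $s/4$.

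Apply Corollary \ref{boxes} at $w$. The conditions defining $Y_\theta$ at a point $x$ depend only on $\rho_x$. The idempotent at $x$ is a combination of operators from $V_x\otimes M$, so it acts through $\omega_x$. It descends along $\rho_x$, which is smooth with connected fibers. By smooth base change and the K\"unneth formula, the stalk of the cube $\cK$ is thus a direct sum of tensor products. Each has one factor in degrees at least $0$, coming from the points of $\Sigma$ outside the blocks, and one arrow for each block $\mathfrak b$. This arrow is the stalk of
\begin{equation}\label{arrow}
Rj_*\omega_{\mathfrak b}\longrightarrow\bigoplus_{\theta\in\Theta(\{\mathfrak b\})}R\iota_{\theta*}\,e_\theta\,\iota_\theta^*Rj_*\omega_{\mathfrak b},\qquad\omega_{\mathfrak b}=\boxtimes_{x\in\mathfrak b}\omega_x.
\end{equation}
In the stalk of $\cK_T$, blocks in $T$ contribute the target of \eqref{arrow}, and the other blocks contribute its fiber. All these complexes lie in degrees at least $0$. So it suffices to prove that \eqref{arrow} is injective on $H^0$ when $\mathfrak b$ is standard.

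Pass to the generic points of the $Y_\theta$. We must show that a vector $v\in\omega$ is zero if it is fixed by $N_x$ for all $x\in\mathfrak b$ and killed by all the $e_\theta$. Use Lemma \ref{room} to write
$$\omega=\bigotimes_{x\in\mathfrak b}\omega(V_x')\otimes\bigotimes_{x\in\mathfrak b}\omega(V_x'')\otimes\omega(V_{\rm rest}).$$
By Theorem \ref{big} and Lemma \ref{weil}(2),
$$v=\sum_{(\lambda_x)\in\cL^{\mathfrak b}}\Bigl(\bigotimes_x\delta'_{\lambda_x}\Bigr)\otimes\Bigl(\bigotimes_x\delta''_{\lambda_x}\Bigr)\otimes v_{(\lambda_x)}.$$
The $e_\theta$ act only on the first factor, and the vectors in the second factor are linearly independent. So each term is killed by all the $e_\theta$. In any given term, some $\lambda$ occurs at $r$ points of the block. Let $\theta$ be a packet of type $\lambda$ at these points. Then $e_\theta\bigotimes_x\delta'_{\lambda_x}\ne0$ by Lemma \ref{weil}(1). Hence $v_{(\lambda_x)}=0$, and $v=0$.

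The same argument applies to each summand of $F_0^{\rm fix}$, because the covers $C_{\lambda,i}$ at $x$ are pulled back along $\rho_x$. There the map on $H^0$ sends $1$ to the constant function $1$, so it is injective.
\end{proof}

\subsection{Moving the marked fibers}

\begin{lemma}\label{conf}
Let $\cF_1,\dots,\cF_h$ be lisse $\Lambda$-sheaves on a smooth curve $X$, at least $g$ of which have no nonzero global section. Then $\boxtimes_j\cF_j$ has no cohomology in degrees less than $g/2$ on the ordered configuration space $\mathrm{PConf}_h(X)$.
\end{lemma}

\begin{proof}
Use the Leray spectral sequence of $\mathrm{PConf}_h(X)\subset X^h$ \cite{Tot}. The $b$-th direct image is a sum of restrictions of $\boxtimes_j\cF_j$ to partial diagonals of codimension $b$. Each such diagonal involves at most $2b$ coordinates, so by the K\"unneth formula its cohomology vanishes below degree $g-2b$. The total degree is thus at least $\max(b,g-b)$.
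\end{proof}

\begin{proposition}\label{moving}
$H^i(Q(T))=0$ for $i<|T|/(2|\cL|)$.
\end{proposition}

\begin{proof}
Put $h=r|T|$. Let $Z^\circ\to Z_T$ be the base change of $S_{n-h}\to W_{n-h}$.

\emph{Step 1: reduction to $Z^\circ$.} By (P1) and (P2), removing the non-mild locus from $Z_T$ does not change $F(T)$ or $F_0(T)$ in degrees less than $2s-2$. Near a mild point, $Z_T$ is defined by conditions on the factors $B_x$ at the marked points only. The condition $w'\in U_{n-h}$ and the sheaf $\pi_*\Lambda$ involve the other factors only. So by Corollary \ref{boxes} and the K\"unneth formula, $\sigma^*\omega^\natural$ is, on the mild locus, the derived direct image of the pullback of $Rj_*\omega$ to $Z^\circ$. The same holds for $\Lambda$. We may therefore compute on $Z^\circ$.

\emph{Step 2: the cohomology sheaves.} Fix $\underline\lambda$ and a point of $Z^\circ$. Let $I=\sum_jI_{x_j,\lambda_j}$, where $\lambda_j$ is the type at $x_j$. If $u\in I^\perp$, its image in $\Phi_{x_j}\otimes M$ lies in $\Phi_{x_j}\otimes\lambda_j$. Hence $(\gamma-1)u\in V_{x_j}\otimes\lambda_j$ for $\gamma\in N_{x_j}$. The same is true if $u$ is only orthogonal to $I'=\sum_jV_{x_j}\otimes\lambda_j$. So the local monodromy acts trivially on $I'^\perp/I'$, and therefore by scalars on $\omega^{I'}$. It fixes the nonzero vector $P_{I',1}\delta_\lambda$, so it acts trivially on $\omega^{I'}\supseteq e_{\underline\lambda}\omega$.

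It follows that $\mathcal E=e_{\underline\lambda}\sigma^*j_*\omega$ is lisse on $Z^\circ$ and that
$$\mathcal H^b(e_{\underline\lambda}\sigma^*Rj_*\omega)=\mathcal E\otimes\sigma^*R^bj_*\Lambda.$$
Moreover,
\begin{equation}\label{Rb}
\sigma^*R^bj_*\Lambda=\bigoplus_{b_1+\dots+b_h=b}\ \bigotimes_j\mathcal R_j^{b_j},
\end{equation}
where $\mathcal R^{b}_j$ is the pullback of $\mathcal R^b$ along the expansion of $(t-x_j)\cdot w'$ at $x_j$. To see this, work on the \'etale neighborhood in $W_n\times\A^h$ on which the factors $D_{x_j}$ exist. Untwist $w$ by the unit $\prod_{i\ne j}(t-x_i)$ modulo $D_{x_j}^2$, and center the remainder at $x_j$. As in Proposition \ref{product}(1), these maps together form a smooth map that pulls back the product of the squarefree loci to $U_n$. This gives \eqref{Rb}. These sheaves are lisse by the choice of $\Omega$.

\emph{Step 3: the sheaf $\mathcal E$ when all packets have type $\lambda$.} Fix a geometric point $w'\in U_{n-h}$ and let the $x_j$ vary. They range over $\mathrm{PConf}_h(X)$ for an open set $X\subseteq\A^1$. Write $V'=V_{w'}$. The stalk $\cV=\bigcap_jV_{x_j}^\perp$ and its dual sit in exact sequences
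\begin{gather}
0\to\bigoplus_j\cA_{w',x_j}\to\cV\to V'\to0,\label{ext1}\\
0\to V'\to V\Big/\sum_jV_{x_j}\to\bigoplus_j\cA_{w',x_j}\to0.\label{ext2}
\end{gather}
A class $\psi\in V'\otimes\lambda^\vee$ is an $\cA_{w'}\otimes\lambda^\vee$-torsor $\mathcal T_\psi$ on $\PP^1$, without automorphisms. In \eqref{ext1} tensored with $\lambda^\vee$, the fiber over $\psi$ is the set $\prod_j\mathcal T_\psi(x_j)$ of trivializations at the marked points.

Under $V'\otimes\lambda$ and the groups $\Rad_{x_j}\otimes M$, the space $\omega^{I'}$ splits into lines $\omega_{\psi,c}$. They are indexed by $\psi\in V'\otimes\lambda^\vee$ and $c=(c_j)$ with $c_j\in\cA_{w',x_j}\otimes\lambda$. The sum of the lines with $c=0$ is $\omega^I$. It is irreducible under $I^\perp/I=V'\otimes M$, which does not vary with the $x_j$, and it contains the flat nonzero section $P_{I,1}\delta_\lambda$. So each $\omega_{\psi,0}$ is constant as the $x_j$ vary.

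A lift $u$ of $c$ in \eqref{ext2} tensored with $\lambda$ gives an isomorphism $[u]:\omega_{\psi,0}\to\omega_{\psi,\pm c}$. Changing $u$ by $v\in V'\otimes\lambda$ multiplies it by $\varepsilon(\langle v,\psi\rangle)$. By the duality of \eqref{ext1} and \eqref{ext2}, the pushout along $\psi$ of the torsor of lifts is, up to sign, the sum of the $R$-torsors $\langle c_j,\mathcal T_\psi(x_j)\rangle$. The signs do not matter because $C_{\lambda,i}=-C_{\lambda,i}$.

Let $\cF_{\psi,i}$ be the direct image, along $C_{\lambda,i}\to X$, of the rank one sheaf attached by $\varepsilon$ to $\langle c,\mathcal T_\psi\rangle$. We have shown that, on $\mathrm{PConf}_h(X)$,
\begin{equation}\label{gas}
\mathcal E\cong\bigoplus_{\psi\in V'\otimes\lambda^\vee}\boxtimes_j\cF_{\psi,i(j)},
\end{equation}
where $i(j)$ is the position of $x_j$ in its packet. By Lemma \ref{weil}(1), $\mathcal C_{\lambda,T}$ maps isomorphically onto the summand $\psi=0$.

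\emph{Step 4: arbitrary types.} Let $\lambda$ be a most frequent type in $\underline\lambda$. Fix a point of $S_{n-h}$, with equation $w'$, and fix the packets of other types. Let only the $h_1$ points in packets of type $\lambda$ vary. They range over some $\mathrm{PConf}_{h_1}(X)$, which we may assume is nonempty.

Let $w''\in W_{n-h_1}$ be the twist of $w'$ at the fixed points. Apply \eqref{gas} at the geometric generic point of the strict localization at $w''$, and specialize to $w''$. Since $\cA$ is locally acyclic along $X$, each $\mathcal T_\psi$ specializes to a torsor. Its class $\psi_0$ is the restriction of $\psi\in H^1(\PP^1,\Psi\otimes\lambda^\vee)$ to the complement of the fixed points. The stalks of $j_*\omega$ inject under generization, so $\mathcal E$ embeds in $\bigoplus_\psi\boxtimes_j\cF_{\psi_0,i(j)}$ on our configuration space. If there is a fixed packet, then by \eqref{mixed} only those $\psi$ occur that pair nontrivially with $\Rad_x\otimes\lambda$ at some fixed point $x$. For these, $\psi_0$ is nonzero on a punctured neighborhood of $x$.

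Let $\overline{\mathcal E}$ be $\mathcal E/\mathcal C_{\lambda,T}$ if $\underline\lambda$ is constant, and $\mathcal E$ otherwise. All these sheaves have finite monodromy. So in both cases the restriction of $\overline{\mathcal E}$ is a direct summand of a sum of sheaves $\boxtimes_j\cF_{\psi_0,i(j)}$ with $\psi_0\ne0$.

\emph{Step 5: vanishing.} Such a $\psi_0$ is trivial on the inertia group at a nodal fiber of $w'$. By Lemmas \ref{mild}(2) and \ref{torsor}, it maps the kernel $G_0$ of $\pi_1(X)\to\SL_2(R)$ onto $A\otimes\Pi'$, with $0\ne\Pi'\subseteq\lambda^\vee$. Choose $i$ such that $g_{\lambda,i}$ pairs nontrivially with $\Pi'$. Then $G_0$ acts by a nontrivial character on the line of every $c\in C_{\lambda,i}$. Hence $H^0(X,\cF_{\psi_0,i})=0$.

At least $|T|/|\cL|$ of the moving points have position $i$. In any summand of \eqref{Rb}, at most $b$ of them have $b_j>0$. By Lemma \ref{conf}, the sheaf $\overline{\mathcal E}\otimes\sigma^*R^bj_*\Lambda$ has no cohomology on our configuration space in degrees less than $(|T|/|\cL|-b)/2$. These configuration spaces are the fibers of a smooth map from $Z^\circ$ to a smooth variety, and the sheaf is lisse. Poincar\'e duality and the Leray spectral sequence with compact supports give the same bound on $Z^\circ$. Adding $b$ proves the proposition.
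\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
The map of Proposition \ref{fixed} factors through $\holim_{|T|\ge s/4}Q(T)$. By Proposition \ref{moving}, this complex has no cohomology in degrees less than $s/(8|\cL|)$. So $H^i(S_n,\overline\omega)=0$ in a range linear in $n$. By the K\"unneth formula the same holds on $S_n^1$.
\end{proof}

\section{Counting rational points over \texorpdfstring{$\F_q$}{Fq}}\label{sec:count}

\subsection{Betti numbers}
The sheaf $\omega$ may be wildly ramified. We bound its Betti numbers by combining the method of Katz \cite{Kat01} with a comparison of wild ramification.

\begin{proposition}\label{betti}
There is a constant $C$ such that $\sum_i\dim H^i(S^1_n,\omega)\le C^n$ for all large $n$.
\end{proposition}

\begin{proof}
On $S_n^1$ the polynomial $\Delta$ has degree $6n-1$. Adjoin as coordinates the inverse of its leading coefficient and the coefficients of the unique minimal B\'ezout relation between $\Delta$ and $\Delta'$. This makes $S_n^1$ a closed subvariety of an affine space, with $O(n)$ variables and $O(n)$ equations of bounded degree. By the affine weak Lefschetz theorem \cite[Corollary 3.4.1]{Kat93}, as used in \cite{Kat01}, it suffices to bound $|\chi_c(Y,\omega)|$ exponentially for all general linear sections $Y$ of $S^1_n$, including $S_n^1$ itself.

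Two virtual constructible $\F_\ell$-sheaves have the \emph{same wild ramification} if, on the strata of some stratification and for suitable normal compactifications, each inertia element of $p$-power order has fixed spaces of equal dimension on them. This relation is preserved by $f^*$ and $Rf_!$ \cite{Vid}, \cite[Theorem 0.1]{Yat}. In particular it implies equality of Euler characteristics.

Where $\Delta\ne0$, the sheaf $\cA/\ell$ has the same wild ramification as $\F_\ell^3$. Indeed, after adding a level $4$ structure, which is a Galois cover of degree prime to $p$, it is pulled back from a tame sheaf on a modular curve. On the zeros of $\Delta$ in $\PP^1\times Y$ it is constant of rank one. Let $\mathcal P$ be the sum of two copies of the permutation $R$-module on the $6n-1$ finite zeros. Pushing forward to $Y$ shows that $(V\oplus R^4)/\ell$ and $\mathcal P/\ell$ have the same wild ramification.

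An element $g$ of $p$-power order has $|H|^{\dim(V/\ell)^g}$ fixed points on $V\otimes H$, and similarly for $\mathcal P$. So the permutation sheaves on $(V\oplus R^4)\otimes H$ and $\mathcal P\otimes H$ also have the same wild ramification. Thus $|H|^4\chi_c(Y,\omega)$ is the Euler characteristic of the cover of $Y$ that parametrizes factorizations of $\Delta$, up to its leading coefficient, into $|H|^2$ ordered monic factors.

This cover is a disjoint union of polynomially many affine varieties, each with $O(n)$ variables and $O(n)$ equations of bounded degree. A variety defined by $e$ equations of degree at most $\delta$ in $N$ variables has $|\chi_c|\le2^e\binom{N+e}{e}(1+\delta)^N$ by \cite[Theorem 5.27]{AS}. This gives the required bound.
\end{proof}

\subsection{Counting surjections from Selmer groups}
We now work over $\F_q$, with $n=2d$. The cubic $Y^2=X^3-27X+54=(X-3)^2(X+6)$ has a split node. So each curve in $\mathfrak E_d$ has a unique minimal equation in which $a$ and $b$ have leading terms $-27t^{4d}$ and $54t^{6d}$. Hence $|\mathfrak E_d|\le q^{10d}$ and $\mathfrak S_d=S^1_{2d}(\F_q)$.

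\begin{lemma}\label{density}
For $q$ and $d$ larger than absolute constants, $|\mathfrak S_d|=q^{10d}(1-O(1/q))$.
\end{lemma}

\begin{proof}
Consider all $q^{10d}$ pairs with the given leading terms. A proportion $1/q$ have $\deg\Delta<12d-1$. For an irreducible $P$ of degree $h\le d$, a proportion at most $2q^{-2h}$ have $P^2\mid\Delta$. These proportions sum to $O(1/q)$.

For $d<h\le6d$, consider the triples $(w,P,P')$ with $0\ne\Delta_w=P^2P'$ and $P$ monic of degree $h$. They form a variety of dimension at most $10d+2-(2d-1)/4$, by Lemma \ref{mild}(1). It is open in a variety defined by equations of degree at most $3$ in $O(d)$ variables. By B\'ezout's inequality it has at most $3^{O(d)}q^{10d+3-d/2}$ rational points, which is negligible.
\end{proof}

For $E\in\mathfrak S_d$, put $\mathbb V=H^1(\PP^1_k,j_*\ad^0T_\ell E)$. By Lemma \ref{mild}(2) the corresponding $H^0$ and $H^2$ vanish, also modulo $\ell$. So $\mathbb V$ is free, $\mathbb V/\ell^\nu=V_E(-1)$, and
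\begin{equation}\label{sel}
\Sel(E)=(\mathbb V\otimes\Q_\ell/\Z_\ell)^{\Frob}.
\end{equation}
This group is finite because $\mathbb V$ has weight $1$ \cite{Del}. Frobenius multiplies the perfect alternating form on $\mathbb V$ by $q$.

\begin{proof}[Proof of Theorem \ref{moments}]
Descend $\omega$ to $\F_q$ as the permutation sheaf on $V(-1)\otimes H$. By \eqref{sel}, its trace at $E$ is
$$|(\mathbb V\otimes H)^{\Frob}|=|\Hom(H^\vee,\Sel(E))|=|\Hom(\Sel(E),H)|.$$
The trace on $\omega^{\Sp(V)}$ is the number of Frobenius-stable orbits. By the description of orbits in the proof of Lemma \ref{weil}, this is $\sum_{H'\subseteq H}|(\wedge^2H')[q-1]|$.

The sheaf $\overline\omega$ is self-dual of weight $0$. By Theorem \ref{vanishing} and Poincar\'e duality, $H^i_c(S^1_{2d},\overline\omega)=0$ for $i\ge20d-2cd$. The trace formula, Deligne's bound \cite{Del}, and Proposition \ref{betti} now give
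$$\Bigl|\sum_{E\in\mathfrak S_d}\Bigl(|\Hom(\Sel(E),H)|-\sum_{H'\subseteq H}|(\wedge^2H')[q-1]|\Bigr)\Bigr|\le C^{2d}q^{10d-cd}.$$
Divide by $|\mathfrak S_d|$, using Lemma \ref{density}, and take $q$ large. Since $|\Hom(\cdot,H)|=\sum_{H'\subseteq H}|\Sur(\cdot,H')|$, the theorem follows by M\"obius inversion over the subgroups of $H$.
\end{proof}

\section{Cohen--Lenstra distribution for modular degrees}\label{sec:CL}

We use Papikian's degree formula \cite{Pap02,Pap07}, together with P\'al's result that the Manin constant occurring in it is a power of $p$ \cite[Proposition 1.2]{Pal}. For a semistable strong Weil curve $E'/\F_q(t)$, they give
\begin{equation}\label{pap}
\ord_\ell m_{E'}=\ord_\ell L(\Sym^2E',2)-\ord_\ell\bigl(\ord_\infty j(E')\bigr).
\end{equation}

\begin{lemma}\label{degree}
If $E\in\mathfrak S_d$, then $\ord_\ell m_E=\ord_\ell|\Sel(E)|$.
\end{lemma}

\begin{proof}
Let $E'$ be the strong Weil curve isogenous to $E$. Up to translation, a minimal parametrization of $E$ is that of $E'$ followed by a minimal isogeny $E'\to E$. This isogeny has degree prime to $\ell$, because $E[\ell]$ is irreducible. Since $\ord_\infty j(E)=-1$, the integer $\ord_\infty j(E')$ is then prime to $\ell$. So \eqref{pap} gives $\ord_\ell m_E=\ord_\ell L(\Sym^2E,2)$.

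Now $L(\Sym^2E,2)=\det(1-\Frob\mid\mathbb V(1))$, and $\mathbb V(1)$ is dual to $\mathbb V$. This determinant therefore equals $\det(1-\Frob\mid\mathbb V)$ up to an $\ell$-adic unit. By \eqref{sel}, the latter has valuation $\ord_\ell|\Sel(E)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\epsilon>0$ and a finite set of finite abelian $\ell$-groups $A$. By \cite[Proposition 8.3]{EVW}, there are $\epsilon'>0$ and finitely many groups $H$ with the following property. If a probability measure on finite abelian $\ell$-groups has its expected number of surjections onto each $H$ within $\epsilon'$ of $1$, then its mass at each $A$ is within $\epsilon$ of $\mu_\ell(A)$.

Let $q\not\equiv1\pmod\ell$ be prime to $6\ell$ and larger than all these $q_H$. By Theorem \ref{moments}, the property applies to the distribution of $\Sel(E)$ on $\mathfrak S_d$ for all large $d$. By Lemma \ref{density}, passing from $\mathfrak S_d$ to $\mathfrak E_d$ changes any proportion by $O(1/q)$. Hence $\delta_A^\pm(q)\to\mu_\ell(A)$.

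Apply this to the finitely many groups of order $\ell^\kappa$. By Lemma \ref{degree} and the mass formula of \cite{CL},
$$\delta_\kappa^\pm(q)\to\sum_{|A|=\ell^\kappa}\mu_\ell(A)=\ell^{-\kappa}\prod_{i>\kappa}(1-\ell^{-i}),$$
as claimed.
\end{proof}

\end{document}
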